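\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1in,right=1.5in,bottom=1.6in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\trdeg}{trdeg}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{Local uniformization of very general valuations}
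\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a henselian form of local uniformization for very general rank one valuations, in every dimension and every positive characteristic: their henselized valuation rings are filtered colimits of smooth algebras. We also eliminate ramification for these valuations after completion. No alteration of the function field is needed. The main step concerns a curve over an imperfect valued field $F$ of finite $p$-rank. With finitely many exceptions, each terminal point of the curve has arbitrarily small neighborhoods whose rings of functions are isomorphic, though in general not $F$-linearly, to Tate algebras over finite extensions of the completion of $F$. For a fourfold fibered in curves, it follows that all but finitely many terminal valuations over each rank one valuation of the base are uniformizable. The exceptional valuations are not treated, so the general problem remains open.
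\end{abstract}

\maketitle

\section*{Introduction}

Zariski's local uniformization problem asks whether every valuation ring of a function field over a perfect field $k$ is a union of smooth $k$-algebras. Zariski solved it in characteristic zero \cite{Zar40}. In characteristic $p>0$ it is known up to dimension three, by the work of Cossart and Piltant \cite{CP19}. In higher dimensions, even the weaker assertion that henselian valuation rings are filtered colimits of smooth algebras is open. So is Kuhlmann's closely related problem of \emph{elimination of ramification}, which asks for a transcendence basis over which the valued function field is unramified \cite{Kuh00}.
\medskip

The difficulty of a valuation is measured by its \emph{transcendence defect}, the amount by which Abhyankar's inequality fails to be an equality. Knaf and Kuhlmann uniformized the valuations of transcendence defect zero \cite{KK05}, together with function fields lying in their completions \cite{KK09}. Arbitrary valuations can be uniformized after a finite extension of the function field, which may be taken separable \cite{KK09} or purely inseparable \cite{Tem13}. Cutkosky and Mourtada \cite{CM19} identified defect as the obstruction to Zariski's original method. Proofs of resolution in all dimensions have been announced in \cite{Hu26,Tia26}; we know of no independent verification of them, and we do not use them.
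\medskip

Temkin's induction on the transcendence defect leads to \emph{terminal} points, that is, points of type $1$ or $4$, on a curve over a valued field $F$. If $F$ is tame, Kuhlmann's henselian rationality theorem describes these points \cite{Kuh19}; see \cite{DL26} for a new proof and \cite{DG26} for recent work over perfect fields. For general $F$, Temkin shows that a terminal point lies in a disc split over a finite extension, but only after a purely inseparable extension of $F$ \cite{Tem13}. This is the source of the alteration in his theorem.
\medskip

We show that the extension of $F$ is unnecessary at all but finitely many points, provided that the isomorphism with a disc is not required to be $F$-linear. For uniformization over $k$, this loss of linearity does no harm.
\medskip

\noindent
\textbf{Main Results.}
Let $k$ be a perfect field of characteristic $p>0$. All valuations below have rank one. An extension of valuations is \emph{terminal} if the residue extension is algebraic and the quotient of the value groups is torsion.
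\begin{enumerate}
\item \emph{Discs over imperfect fields} (Theorems~\ref{thm:finite} and~\ref{thm:disc}).
Let $C$ be a normal projective curve over a henselian valued field $F$ of characteristic $p$ with $[F:F^p]<\infty$. Let $e$ be the degree of a closed point, and set $\gamma=e-\chi(\cO_C)$. With at most $2\gamma$ exceptions, each terminal point of $C$ has arbitrarily small neighborhoods whose completed rings of functions are isometrically isomorphic to one-variable Tate algebras over finite extensions of $\wh F$.

\item \emph{Very general valuations} (Theorem~\ref{thm:general} and Corollary~\ref{cor:countable}).
Suppose that $k$ is countable, for instance $k=\overline{\FF}_p$. Let $K_0\subset\dots\subset K_d=K$ be function fields over $k$, each of transcendence degree one over the preceding one. Starting from an Abhyankar valuation of $K_0$, choose successive terminal extensions. If each choice avoids a certain countable set, then the henselized valuation ring of $K$ is a filtered colimit of smooth $k$-algebras, and $\wh K$ is unramified over the closure of a field generated over $k$ by $\trdeg_kK$ elements. If $\wh K/K$ is moreover separable, then ramification is eliminated in $K$ itself, and the henselized valuation ring is a union of smooth subalgebras.

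\item \emph{An explicit criterion} (Corollary~\ref{cor:index}).
Over any perfect $k$, the same conclusions hold whenever each step of the tower has infinite ramification index or infinite residue degree.

\item \emph{Fourfolds} (Theorem~\ref{thm:fourfolds}).
Let $F\subset K$ be function fields of transcendence degrees three and four over $k$. Over each valuation of $F$, all but finitely many terminal valuations of $K$ have a henselized valuation ring that is a filtered colimit of smooth $k$-algebras.
\end{enumerate}
\medskip

Every rank one valuation of a function field arises from a tower as in (2), with $d$ equal to its transcendence defect. There is no restriction on $K$, on $d$, or on $p$. We emphasize, however, that we do not prove local uniformization in full. We say nothing about the exceptional valuations or about higher rank, and our smooth algebras map to the henselization of the valuation ring.
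\medskip

\noindent
\textbf{Strategy of proof.}
Over the completed algebraic closure of $F$, a terminal point lies in a disc $D$. Let $c$ be a closed point of minimal degree meeting $D$. On the affine line, Mac Lane's theory of key polynomials \cite{Mac36} rests on two facts: the point $c$ is cut out on $D$ by one equation, and every element of $F(c)^\times$ is the value of a unit on $D$. A Riemann--Roch count, akin to Thue's lemma on congruences, shows that on any curve these facts fail for at most $2\gamma$ members of a disjoint family of discs.
\medskip

A unit on a disc is almost constant on a smaller disc. Representing elements of $F(c)$ by units therefore gives an approximate embedding of $F(c)$ into the functions on the smaller disc. We correct it to a true embedding using the theorem of Gabber and Ramero that the cotangent complex of a valuation ring is flat \cite{GR03}. This deformation argument is of the kind that underlies Cohen's structure theorem and Scholze's tilting equivalence \cite{Sch12}. We then induct on the transcendence defect, as in \cite{KK09,Tem13}, and return from completions by the approximation method of Tougeron and Artin \cite{Art69}.
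\medskip

\noindent
\textbf{Structure of the paper.}
Section~1 defines the uniformization properties and proves the result on approximate homomorphisms. Section~2 treats curves over a valued field. Section~3 contains the applications to function fields and ends with the question that we leave open.

\section{Preliminaries}

\subsubsection*{Conventions}
A \emph{valued field} is a field of characteristic $p>0$ with a nontrivial real non-archimedean absolute value. We write $F^\circ$ for its valuation ring and $F^h\subset\wh F$ for its henselization and completion. We say that $F$ has \emph{finite $p$-rank} if $[F:F^p]<\infty$. In that case $[\wh F:\wh F^p]\le[F:F^p]$, because finite-dimensional $\wh F^p$-subspaces of $\wh F$ are closed. For an extension $K/F$ of valued fields, $i(K/F)\le\infty$ denotes the product of the ramification index and the residue degree.

The unit ball of a normed ring $A$ is denoted by $A^\circ$. For a complete valued field $L$ and a real number $\lambda>0$, we write $L\langle T/\lambda\rangle$ for the completion of $L[T]$ in the norm $|\sum a_iT^i|=\max|a_i|\lambda^i$.

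Throughout, $k$ is a perfect field of characteristic $p$. A \emph{valued function field} is a valued field finitely generated over $k$ whose absolute value is trivial on $k$.

\subsection{Uniformization properties}

\begin{defn}
Let $K$ be a valued function field of transcendence degree $n$, and set $V=(K^h)^\circ$. We consider the following properties.
\begin{itemize}
\item[(U)] $V$ is a filtered colimit of smooth $k$-algebras.
\item[(U$^+$)] $V$ is a filtered union of smooth $k$-subalgebras.
\item[(E)] There are $t_1,\dots,t_n\in\wh K$ such that $\wh K$ is a finite unramified extension of the closure of $k(t_1,\dots,t_n)$.
\item[(E$^+$)] There is a transcendence basis $t_1,\dots,t_n$ of $K$ such that $K^h$ is a finite unramified extension of $k(t_1,\dots,t_n)^h$.
\end{itemize}
\end{defn}

Thus (U$^+$) is local uniformization inside the henselization, and (E$^+$) is elimination of ramification.

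\begin{lemma}\label{lem:criterion}
Suppose that, for every finitely generated $k$-subalgebra $R\subset K^\circ$ with fraction field $K$, the inclusion $R\to V$ factors through a smooth $k$-algebra $S$. Then $K$ satisfies (U). If $S$ can always be chosen of dimension at most $n$, then $K$ satisfies (U$^+$).
\end{lemma}

\begin{proof}
The ring $V$ is a filtered colimit of \'etale $K^\circ$-algebras. A map from a finitely generated $k$-algebra to $V$ therefore factors through an \'etale algebra $R'$ over some such $R$, and hence through the smooth algebra $R'\otimes_RS$. This is the usual criterion for (U). We may replace $R'\otimes_RS$ by the integral factor through which it maps to $V$. Its image contains $R$, so if its dimension is at most $n$, it injects into $V$.
\end{proof}

\begin{example}\label{ex:known}
A valued function field $K$ is \emph{Abhyankar} if $\trdeg_kK$ equals the rational rank of the value group plus the transcendence degree of the residue field. Finite extensions of Abhyankar fields are Abhyankar. Since $k$ is perfect, \cite[Theorems~1.1 and~3.4]{KK05} show that such a field admits smooth local uniformization and satisfies (E$^+$). It therefore has all four properties. By resolution in dimension at most three \cite[Theorem~1.1]{CP19}, every valued function field of transcendence degree at most three satisfies (U$^+$).
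\end{example}

\subsection{Approximate homomorphisms}
We use the following theorem of Gabber and Ramero \cite[Theorem~6.5.8(ii) and Corollary~6.5.21]{GR03}: for a valuation ring $W$ of characteristic $p$, the cotangent complex $\mathbb L_{W/\FF_p}$ is concentrated in degree zero, and $\Omega_{W/\FF_p}$ is torsion-free.

\begin{lemma}\label{lem:ext}
Let $L$ be a valued field of finite $p$-rank with dense value group. Let $M$ be an $L^\circ$-module killed by a nonzero element. Then $\Ext^1_{L^\circ}(\Omega_{L^\circ/\FF_p},M)$ is killed by the maximal ideal $\mathfrak m$ of $L^\circ$.
\end{lemma}

\begin{proof}
The module $\Omega_{L^\circ/\FF_p}$ is torsion-free of finite rank, so it has a finite filtration whose quotients are nonzero submodules $J\subset L$. Since $\mathfrak m^2=\mathfrak m$, it suffices to treat $\Ext^1(J,M)$. If $J=L$, this is an $L$-vector space killed by a nonzero element, hence zero. Otherwise $J$ is bounded. Given $\epsilon\in\mathfrak m$, there is then $y\in J$ with $\epsilon J\subset yL^\circ$. Multiplication by $\epsilon$ on $J$ factors through a free module, so $\epsilon$ kills $\Ext^1(J,M)$.
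\end{proof}

The next result takes the place of the existence of coefficient fields.

\begin{theorem}\label{thm:stability}
Let $L$ be a complete valued field of finite $p$-rank, and let $A$ be an $\FF_p$-algebra that is complete for a multiplicative non-archimedean norm. Let $0<\theta<\theta'<1$. Suppose that $u\colon L\to A$ is a map with $u(L^\times)\subset A^\times$ such that, for all $x,y\in L$,
\begin{gather*}
|u(x)|=|x|,\qquad |u(xy)-u(x)u(y)|\le\theta|xy|,\\
|u(x+y)-u(x)-u(y)|\le\theta\max(|x|,|y|).
\end{gather*}
Then there is a ring homomorphism $s\colon L\to A$ with $|s(x)-u(x)|\le\theta'|x|$ for all $x\in L$.
\end{theorem}

\begin{proof}
Write $I_r=\{a\in A:|a|\le r\}$. The map $u$ induces a ring homomorphism $s_0\colon L^\circ\to A^\circ/I_\theta$.

Suppose first that $L$ is discretely valued, so that $L=\kappa((\pi))$. The field $\kappa$ is formally smooth over $\FF_p$. Lifting successively along the square-zero extensions $A^\circ/I_{r^2}\to A^\circ/I_r$, we lift $s_0|_\kappa$ to a homomorphism $\sigma\colon\kappa\to A^\circ$. Set
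\[
s\Bigl(\sum a_i\pi^i\Bigr)=\sum\sigma(a_i)u(\pi)^i.
\]
Truncating the series of $x$ with an error of at most $\theta|x|$ and applying the hypotheses on $u$, we get $|s(x)-u(x)|\le\theta|x|$.
\medskip

Now suppose that the value group is dense. Choose $\epsilon\in L$ whose absolute value $\eta$ satisfies $\eta<1$ and $\theta/\eta^2\le\theta'$. Put $r_0=\theta$ and $r_{j+1}=(r_j/\eta)^2$. Then $r_j=\eta^2(\theta/\eta^2)^{2^j}$ decreases to zero. We construct homomorphisms $s_j\colon L^\circ\to A^\circ/I_{r_j}$ with $s_{j+1}\equiv s_j$ modulo $I_{r_j/\eta}$.

Suppose that $s_j$ has been constructed, and write $r=r_j$. Let $b\in A^\circ$ lift $s_j(\epsilon)$. Since $|b-u(\epsilon)|\le\theta/\eta<\eta$, the element $b$ is a unit of $A$ of norm $\eta$. There is a morphism from the square-zero extension $A^\circ/I_{r^2}\to A^\circ/I_r$ to the square-zero extension $A^\circ/I_{(r/\eta)^2}\to A^\circ/I_{r/\eta}$. On kernels it is the natural map
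\[
\mu\colon M=I_r/I_{r^2}\longrightarrow M'=I_{r/\eta}/I_{(r/\eta)^2}.
\]
Both kernels are $L^\circ$-modules through $s_j$, and $M$ is killed by a power of $\epsilon$. Division by $b$ defines a linear map $\nu\colon M\to M'$ with $\mu=\epsilon\nu$.

Let $o\in\Ext^1(\Omega_{L^\circ/\FF_p},M)$ be the obstruction to lifting $s_j$ along the first extension \cite[III.2.2]{Ill71}. The obstruction to lifting its reduction along the second extension is $\mu_*o=\nu_*(\epsilon o)$. This vanishes by Lemma~\ref{lem:ext}, and we obtain $s_{j+1}$.

The maps $s_j$ converge to a homomorphism $s\colon L^\circ\to A^\circ$ with $|s(x)-u(x)|\le\theta/\eta$. If $\eta\le|x|\le1$, this gives
\[
s(x)\in u(x)(1+I_{\theta'}).
\]
Every nonzero element of $L^\circ$ is a product of such elements, and $u$ is multiplicative modulo the group $1+I_{\theta'}$. The same relation therefore holds for all nonzero $x\in L^\circ$. In particular $s(x)$ is a unit of $A$, so $s$ extends to $L$, and the relation persists there.
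\end{proof}

We also need a perturbation lemma. Results of this type appear in Temkin's work; see \cite{Tem21}.

\begin{lemma}\label{lem:perturb}
Let $L$ be a complete valued field with a $p$-basis $t_1,\dots,t_n$, and let $0<\theta<1$. If $t'\in L^n$ is sufficiently close to $t$, there is an automorphism $\sigma$ of $L$ with $\sigma(t_i)=t_i'$ and $|\sigma(x)-x|\le\theta|x|$ for all $x$. It is the identity on every perfect subfield.
\end{lemma}

\begin{proof}
Let $x\mapsto\sum_\alpha D_\alpha(x)h^\alpha$ be the Taylor homomorphism $L\to L[[h_1,\dots,h_n]]$ sending $t_i$ to $t_i+h_i$. If $q$ is a power of $p$ exceeding every $\alpha_i$, then $D_\alpha$ is $L^q$-linear.

All norms on the finite-dimensional $L^p$-space $L$ are equivalent. Hence there is $c\ge1$ such that every term in the expansion of $x$ in the basis $(t^\beta)_{0\le\beta_i<p}$ has absolute value at most $c|x|$. By iteration, the corresponding constant for the basis $(t^\beta)_{0\le\beta_i<q}$ over $L^q$ is at most $c^{1+p+\dots+q/p}\le c^q$. For $\alpha\ne0$ we may take $q\le p\sum\alpha_i$, so
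\[
|D_\alpha(x)|\le|x|\prod_i\bigl(c^p/|t_i|\bigr)^{\alpha_i}.
\]
If $|t_i'-t_i|\le\theta c^{-p}|t_i|$, the series $\sigma(x)=\sum D_\alpha(x)(t'-t)^\alpha$ converges and defines a homomorphism with $|\sigma(x)-x|\le\theta|x|$. It is isometric, and it is surjective by successive approximation. For $\alpha\neq0$, the operator $D_\alpha$ vanishes on perfect subfields.
\end{proof}

\section{Terminal points on curves over imperfect valued fields}

In this section, $F$ is a henselian valued field of finite $p$-rank, and $C$ is an integral normal projective curve over $F$ with function field $K$. We do not assume that $C$ is smooth or geometrically reduced. Fix a closed point $\infty\in C$ of degree $e$, and set
\[
\chi=\chi(\cO_C),\qquad\gamma=e-\chi\ge0.
\]
Degrees and dimensions are taken over $F$.

\subsection{Ordinary and exceptional points}
Let $F^a$ be an algebraic closure of $F$, and let $\bF$ be its completion. Choose a compositum $KF^a$, and let $\wt C\to C$ be the corresponding smooth projective curve over $F^a$. A \emph{disc} will mean an affinoid domain of the Berkovich curve $\wt C_{\bF}^{\mathrm{an}}$ isomorphic to the closed unit disc. A closed point $c\in C$ \emph{meets} a disc $D$ if some point of $\wt C$ above $c$ lies in $D$. Since $\wt C(F^a)$ is dense in $\wt C(\bF)$, every disc meets a closed point. We write $d(D)$ for the least degree of such a point.

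A function $f\in K^\times$ is a \emph{unit on $D$} if none of its zeros or poles meets $D$. In a coordinate $z$ on $D$, it then has an expansion
\begin{equation}\label{eq:unit}
f=a_0+a_1z+a_2z^2+\cdots,\qquad |a_i|<|a_0|\quad(i\ge1).
\end{equation}
In particular, $|f|$ is constant on $D$.

A \emph{terminal point} $x$ of $C$ is a terminal extension $|\cdot|_x$ to $K$ of the absolute value of $F$. For each such $x$, fix a lift $\tilde x\in\wt C_{\bF}^{\mathrm{an}}$. It has type $1$ or $4$ and does not belong to $\wt C(F^a)$. By the semistable reduction theorem, $\tilde x$ has a fundamental system of neighborhoods consisting of discs; see \cite[Chapter~4]{Ber90} or \cite{BPR13}.

\begin{defn}
A \emph{marked neighborhood} of $x$ is a disc $D\ni\tilde x$ that does not meet $\infty$, together with a coordinate $z$ on $D$, such that $|z(\tilde x)|<1$ and the origin lies above a closed point $c$ of degree $d(D)$. It is \emph{good} if the following conditions hold.
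\begin{enumerate}
\item[(a)] There is $\varphi\in K^\times$ with a simple zero at $c$ and no other zero or pole meeting $D$.
\item[(b)] Every element of $F(c)^\times$ is the value at $c$ of a function in $K^\times$ that is a unit on $D$.
\end{enumerate}
We call $x$ \emph{ordinary} if, for every finite set of closed points of $C$, it has a good marked neighborhood meeting none of them. Otherwise we call it \emph{exceptional}.
\end{defn}

\begin{lemma}\label{lem:marked}
Every disc containing $\tilde x$ contains a marked neighborhood of $x$ that avoids any prescribed finite set of closed points.
\end{lemma}

\begin{proof}
The closed subdiscs containing $\tilde x$ form a chain $(D_\rho)$, indexed by the radii $\rho\in|\bF^\times|$ in an interval $(r,1]$. The small ones avoid $\infty$ and the prescribed set. The function $\rho\mapsto d(D_\rho)$ is monotone and integer-valued, so there are $\rho'<\rho$ arbitrarily close to $r$ with $d(D_{\rho'})=d(D_\rho)$. Take $D=D_\rho$, with origin at a point of minimal degree in $D_{\rho'}$.
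\end{proof}

\subsection{Finiteness of the exceptional set}

\begin{lemma}\label{lem:RR}
Let $c_1,\dots,c_N$ be distinct closed points other than $\infty$, and let $W\subset\bigoplus_iF(c_i)$ be an $F$-subspace of codimension $w$. Then there is $h\in K^\times$, regular outside $\infty$, with $(h(c_i))_i\in W$, whose zeros outside $\infty$ have total degree at most $w+\gamma$.
\end{lemma}

\begin{proof}
Let $m$ be the least integer with $me+\chi>w$. Then $me\le w+\gamma$. Since $\dim H^0(C,\cO(m\infty))\ge me+\chi>w$, a nonzero section satisfies the $w$ linear conditions.
\end{proof}

\begin{prop}\label{prop:count}
Let $D_1,\dots,D_N$ be marked neighborhoods, with marked closed points $c_i$ of degrees $d_i$. Suppose that no closed point meets two of them.
\begin{enumerate}
\item If all of them fail (a), then $\sum_id_i\le\gamma$.
\item If all of them fail (b), then $\sum_i\max(1,d_i-\gamma)\le\gamma$.
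\end{enumerate}
\end{prop}

\begin{proof}
For (1), apply Lemma~\ref{lem:RR} with $W=0$. The resulting function $h$ vanishes at each $c_i$. Since (a) fails, either this zero is multiple or another zero meets $D_i$. By the minimality of $d_i$, the zeros meeting $D_i$ have total degree at least $2d_i$. Hence $2\sum d_i\le\sum d_i+\gamma$.
\medskip

For (2), let $G_i\subsetneq F(c_i)^\times$ be the group of values at $c_i$ of units on $D_i$. Let $m_i\ge0$ be the largest integer with $m_ie<d_i$. The zeros of a nonzero section of $\cO(m_i\infty)$ have degree less than $d_i$, so such a section is a unit on $D_i$. Evaluation at $c_i$ therefore maps $H^0(C,\cO(m_i\infty))$ isomorphically onto a subspace $W_i\subset G_i\cup\{0\}$, and
\[
\dim W_i\ge\max(1,m_ie+\chi)\ge\max(1,d_i-\gamma).
\]
Choose $\alpha_i\in F(c_i)^\times$ outside $G_i$. Then $\alpha_iW_i$ is disjoint from $G_i$. Apply Lemma~\ref{lem:RR} with $W=\bigoplus\alpha_iW_i$. Since $h(c_i)\notin G_i$, the function $h$ is not a unit on $D_i$. It therefore has a zero meeting $D_i$, necessarily of degree at least $d_i$. Thus
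\[
\sum_id_i\le\sum_i(d_i-\dim W_i)+\gamma,
\]
which proves the assertion.
\end{proof}

\begin{theorem}\label{thm:finite}
The curve $C$ has at most $2\gamma$ exceptional terminal points. If $x$ is exceptional, then every disc containing $\tilde x$ meets a closed point of degree at most $2\gamma$, and $i(K/F)\le2\gamma$ for the absolute value $|\cdot|_x$.
\end{theorem}

\begin{proof}
Let $x_1,\dots,x_N$ be distinct exceptional points. For each pair, choose a function in $K^\times$ having different absolute values at the two points. By Lemma~\ref{lem:marked}, there are marked neighborhoods $D_i$ of $x_i$ that are not good and on which all these functions are units. The residue field of a closed point carries a unique absolute value extending that of $F$. It follows from \eqref{eq:unit} that no closed point meets two of the $D_i$. By Proposition~\ref{prop:count}, at most $\gamma$ of them fail (a), and at most $\gamma$ fail (b).
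\medskip

Applied to a single marked neighborhood $D$ that is not good, the same proposition gives $d(D)\le2\gamma$. This proves the second assertion. For the last one, let $m\le i(K/F)$ be an integer. There are $f_1,\dots,f_m\in K^\times$ with
\[
\Bigl|\sum a_jf_j\Bigr|_x=\max_j|a_jf_j|_x\qquad(a_j\in F).
\]
Choose a marked neighborhood $D$ of $x$ that is not good and on which the $f_j$ are units. By \eqref{eq:unit}, we have $|f_j-f_j(c)|<|f_j|$ at $\tilde x$. The values $f_j(c)$ are therefore linearly independent over $F$, and $m\le d(D)\le2\gamma$.
\end{proof}

\subsection{The structure of good neighborhoods}

\begin{theorem}\label{thm:disc}
Let $(D,z)$ be a good marked neighborhood of $x$, with marked point $c$, and let $\varphi$ be as in (a). Fix a real number $\theta$ with $|z(\tilde x)|<\theta<1$. Let $A$ be the completion, for the supremum norm on $\{|z|\le\theta\}$, of the ring of functions in $K$ having no pole there. Let $\lambda$ be the norm of $\varphi$ in $A$, and let $L$ be the completion of $F(c)$. Then there is an isometric ring isomorphism
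\[
L\langle T/\lambda\rangle\xrightarrow{\ \sim\ }A,\qquad T\longmapsto\varphi,
\]
which is linear over every perfect subfield of $F$.
\end{theorem}

\begin{proof}
For $0<\rho\le1$, write $|\cdot|_\rho$ for the supremum norm on $\{|z|\le\rho\}$. It is multiplicative. We regard $A$ as a closed subring of $\bF\langle z/\theta\rangle$. The origin of $D$ gives an embedding $L\subset\bF$.

For $\alpha\in F(c)^\times$, use (b) to choose a unit $u(\alpha)\in K^\times$ on $D$ with value $\alpha$ at $c$, and set $u(0)=0$. By \eqref{eq:unit},
\begin{equation}\label{eq:approx}
|u(\alpha)-\alpha|_\theta\le\theta|\alpha|.
\end{equation}
For $\alpha\in L$ outside $F(c)$, set $u(\alpha)=u(\alpha_0)$, where $\alpha_0\in F(c)$ satisfies $|\alpha-\alpha_0|\le\theta|\alpha|$. Then \eqref{eq:approx} holds on all of $L$, so $u\colon L\to A$ satisfies the hypotheses of Theorem~\ref{thm:stability}. Fix $\theta'\in(\theta,1)$. We obtain a homomorphism $s\colon L\to A$ with
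\begin{equation}\label{eq:section}
|s(\alpha)-u(\alpha)|_\theta\le\theta'|\alpha|,\qquad|s(\alpha)-\alpha|_\theta\le\theta'|\alpha|.
\end{equation}
If $\alpha$ lies in a perfect subfield of $F$, we may apply the second inequality to $\alpha^{1/p^m}$ and raise it to the power $p^m$. Letting $m$ tend to infinity gives $s(\alpha)=\alpha$.

Define $\Phi\colon L\langle T/\lambda\rangle\to A$ by $\Phi(\sum\alpha_iT^i)=\sum s(\alpha_i)\varphi^i$. Since $\varphi$ vanishes at the origin, it maps $\{|z|\le\theta\}$ onto the disc of radius $\lambda$ about zero. Hence $|\sum\alpha_i\varphi^i|_\theta=\max|\alpha_i|\lambda^i$, and \eqref{eq:section} shows that $\Phi$ is an isometry.
\medskip

It remains to prove surjectivity. Let $f\in K$ have no pole on $\{|z|\le\theta\}$. It then has no pole on $\{|z|\le\rho\}$ for some $\rho\in(\theta,1]$. Define recursively
\[
f_0=f,\qquad\alpha_i=f_i(c),\qquad f_{i+1}=\frac{f_i-u(\alpha_i)}{\varphi}.
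\]
By (a), none of the $f_i$ has a pole on $\{|z|\le\rho\}$. Since $|u(\alpha_i)|_\rho=|\alpha_i|\le|f_i|_\rho$, induction gives $|f_i\varphi^i|_\rho\le|f|_\rho$. The same argument applies with $\theta$ in place of $\rho$, so $|\alpha_i|\lambda^i\le|f_i\varphi^i|_\theta\le|f|_\theta$. Moreover, $f_i\varphi^i$ vanishes to order at least $i$ at the origin, whence
\[
|f_i\varphi^i|_\theta\le(\theta/\rho)^i|f|_\rho\longrightarrow0.
\]
It follows that $f=\sum u(\alpha_i)\varphi^i$ in $A$. By \eqref{eq:section},
\[
\Bigl|f-\Phi\Bigl(\sum\alpha_iT^i\Bigr)\Bigr|_\theta\le\theta'|f|_\theta.
\]
By density, every $a\in A$ is within $\theta'|a|_\theta$ of the image of $\Phi$. This image is a closed subgroup, so it is all of $A$.
\end{proof}

At a point approximated by rational points, the isomorphism can be made $F$-linear. This gives henselian rationality without any tameness assumption on $F$.

\begin{corollary}
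Suppose that $\infty$ is $F$-rational, so that $\gamma$ is the arithmetic genus of $C$. Consider the terminal points $x$ such that every disc containing $\tilde x$ meets $C(F)$. For all but at most $\gamma$ of them, there is $\varphi\in K$ with $K^h=F(\varphi)^h$.
\end{corollary}

\begin{proof}
For these points $F(c)=F$, so (b) is automatic. The proof of Theorem~\ref{thm:finite} shows that at most $\gamma$ of them are exceptional. For the others, we may take $s$ to be the inclusion of $\wh F$ in the proof of Theorem~\ref{thm:disc}. Then $F(\varphi)$ is dense in $K$. Since $\varphi$ is a uniformizer at a rational point, $K/F(\varphi)$ is separable. A henselian valued field is separably closed in its completion, so $K\subset F(\varphi)^h$.
\end{proof}

\begin{remark}\label{rem:nonhenselian}
Let $F$ be a valued field of finite $p$-rank that need not be henselian, and let $K/F$ be finitely generated of transcendence degree one. The ring $K\otimes_FF^h$ is a finite product of function fields over $F^h$. A terminal extension to $K$ determines a terminal point of one of the corresponding curves, namely the one with function field $KF^h\subset K^h$. We call the extension \emph{ordinary over $F$} if this point is ordinary. By Theorem~\ref{thm:finite}, all but finitely many terminal extensions are ordinary, including all those with $i(K/F)=\infty$.
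\end{remark}

\section{Uniformization of valued function fields}

\subsection{Ascent along an ordinary point}
Let $K$ be a valued function field of transcendence degree $n$. A separating transcendence basis of $K$ is a $p$-basis of $K$, and it generates $\wh K$ over $\wh K^p$. Hence $\wh K/K$ is separable if and only if $[\wh K:\wh K^p]=p^n$.

\begin{lemma}\label{lem:E}
If $K$ satisfies (E) and $\wh K/K$ is separable, then $K$ satisfies (E$^+$).
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_n$ be as in (E). They generate $\wh K$ over $\wh K^p$, so they form a $p$-basis. By Lemma~\ref{lem:perturb}, an isometric $k$-automorphism of $\wh K$ moves them into $K$. We may thus assume that $t_i\in K$. They are then $p$-independent in $K$, so $K/k(t)$ is finite and separable. The extension $K^h/k(t)^h$ therefore has the same degree and the same residue extension as its completion, which is unramified.
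\end{proof}

\begin{prop}\label{prop:ascent}
Let $F\subset K$ be valued function fields with $\trdeg_FK=1$. Suppose that the absolute value of $K$ is terminal and ordinary over $F$.
\begin{enumerate}
\item If every finite valued extension of $F$ satisfies (E), then so does $K$.
\item If every finite valued extension of $F$ satisfies (U), then so does $K$.
\item Suppose that every finite valued extension $F_1$ of $F$ with $\wh F_1/F_1$ separable satisfies (U$^+$). If $\wh K/K$ is separable, then $K$ satisfies (U$^+$).
\end{enumerate}
\end{prop}

\begin{proof}
Set $n=\trdeg_kK$ and $V=(K^h)^\circ$. We shall verify the criterion of Lemma~\ref{lem:criterion}. Let
\[
R=k[a_1,\dots,a_N]=k[X_1,\dots,X_N]/I\subset K^\circ
\]
have fraction field $K$, with all $a_j$ nonzero, and put $r=N-n$. Since $R$ is generically smooth, after renumbering there are $f=(f_1,\dots,f_r)$ in $I$ and a polynomial $g\notin I$ with the following properties: $gI\subset(f)$, and if $(J\mid J')$ is the Jacobian matrix of $f$, with $J$ of size $r\times r$, then $\delta=\det J$ satisfies $\delta(a)\ne0$. In particular, $a_{r+1},\dots,a_N$ is a separating transcendence basis.
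\medskip

\emph{Step 1: a disc.}
Choose a good marked neighborhood on which $a_1,\dots,a_N$ and $\delta(a)$ are units. Their absolute values are constant on it. Theorem~\ref{thm:disc} therefore gives a factorization of the inclusion into homomorphisms of $k$-algebras
\[
R\longrightarrow A^\circ\xrightarrow{\ \iota\ }\wh K^\circ,\qquad A=\wh{F'}\langle T/\lambda\rangle,
\]
with $\delta(a)$ invertible in $A$. Here $F'=F^h(c)$ is the henselization of a finite valued extension of $F$, and $\iota\colon A\to\wh K$ is evaluation at the given point. It does not increase norms, so it is isometric on $\wh{F'}$. If the value group of $F'$ is dense, we vary $\theta$ in Theorem~\ref{thm:disc} so that $\lambda\in|F'^\times|$, and rescale $T$ to arrange $\lambda=1$.

The field $\wh K$ is topologically generated by $\iota(\wh{F'})$ and $\iota(T)$. Adjoining $\iota(T)$ to the elements provided by (E) for $F'$ proves (1), because unramified extensions remain unramified after base change. We also obtain
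\[
[\wh K:\wh K^p]\le p\,[\wh{F'}:\wh{F'}^{\,p}].
\]
Thus, in case (3), the last index equals $p^{n-1}$, and $F'^\circ$ is a filtered union of smooth algebras of dimension at most $n-1$. In case (2), it is a filtered colimit of smooth algebras.
\medskip

\emph{Step 2: polynomial functions on the disc.}
The ring $B=F'[T]\cap A^\circ$ is dense in $A^\circ$. We claim that, for every finitely generated $k$-subalgebra $B_0\subset B$, the map $B_0\to\wh K^\circ$ factors through a smooth $k$-algebra, of dimension at most $n$ in case (3).

If $\lambda=1$, this follows from $B=F'^\circ[T]$. Otherwise $F'$ is discretely valued, with uniformizer $\pi$. Then $B_0$ lies in the $F'^\circ$-algebra generated by finitely many monomials $\pi^iT^j\in B$, among which we include $\pi$. The linear form
\[
\ell(i,j)=-\log|\iota(\pi)^i\iota(T)^j|
\]
is nonnegative on their exponents. Choose a complete regular fan in the dual plane such that each of these exponents has constant sign on the relative interior of each cone. Let $\tau$ be the cone whose relative interior contains $\ell$, and let $P=\tau^\vee\cap\ZZ^2$. The monoid $P$ contains our exponents, $\ell$ is nonnegative on $P$, and $k[P]$ is smooth of dimension two and flat over $k[\pi]$. We obtain
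\[
B_0\subset F'^\circ\otimes_{k[\pi]}k[P]\longrightarrow\wh K^\circ.
\]
Write $F'^\circ$ as a filtered colimit of smooth $k$-algebras $S_\beta$, each equipped with a compatible lift of $\pi$. This lift is not in the square of the maximal ideal at the center of the valuation. Since $k$ is perfect, $S_\beta$ is smooth over $k[\pi]$ at that center. The inclusion of $B_0$ therefore factors through $S'_\beta\otimes_{k[\pi]}k[P]$ for a localization $S'_\beta$ of some $S_\beta$ that is smooth over $k[\pi]$. This proves the claim.
\medskip

\emph{Step 3: an approximate solution.}
Since $\delta(a)$ is a unit of $A$, there is a nonzero $\alpha\in F'^\circ$ with $|\delta(a)-\alpha|<|\alpha|$ in $A$. Let $0<\varepsilon<1$, and choose $y\in B^N$ with $|y-a|\le\varepsilon|\alpha|^2$ in $A$. Then
\[
\delta(y)=\alpha\eta,\qquad f(y)=\alpha^2b,
\]
where $\eta\in B$ satisfies $|\eta-1|<1$ and $b\in B^r$ satisfies $|b|\le\varepsilon$. Apply Step~2 to $B_0=k[y,\alpha,\eta,b]$ to obtain
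\[
B_0\longrightarrow S\xrightarrow{\ \psi\ }\wh K^\circ
\]
with $S$ smooth. We may invert $\eta$ in $S$. Put $\Delta=\delta(y)\in S$. Introduce vectors of variables $U$ and $U'$ of lengths $r$ and $n$, and set
\[
X(U,U')=y+\Bigl(\Delta\operatorname{adj}J(y)\,\bigl(U-J'(y)U'\bigr),\ \Delta^2U'\Bigr).
\]
Taylor's formula gives $f(X(U,U'))=\Delta^2G(U,U')$, where $G$ has coefficients in $S$ and
\[
G(U,U')=\eta^{-2}b+U+(\text{terms of degree at least two}).
\]
\medskip

\emph{Step 4: proof of (2).}
We have $|\psi(\eta)|=1$ and $|a-\psi(y)|<|\psi(\Delta)|^2$. Since $S$ is smooth and $K^h$ is henselian, the $K^h$-points of $S$ are dense in its $\wh K$-points. We may thus replace $\psi$ by a nearby homomorphism $S\to V$ satisfying the same two conditions.

After applying $\psi$, the linear system $X(U,U')=a$ has a unique solution, and its entries lie in the maximal ideal of $V$. This solution is a zero of $G$, and $\det(\partial G/\partial U)$ is a unit there. Hence $\psi$ extends to the smooth algebra
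\[
\bigl(S[U,U']/(G)\bigr)\bigl[\det(\partial G/\partial U)^{-1}\bigr].
\]
Let $S'$ be the integral factor through which this extension passes. In $S'$, the vector $X=X(U,U')$ satisfies $f(X)=0$. Moreover, $g(X)\ne0$, because its image is $g(a)$. Since $gI\subset(f)$, all of $I$ vanishes at $X$. We obtain the required factorization $R\to S'\to V$.
\medskip

\emph{Step 5: proof of (3).}
We now keep the map $\psi$ of Step~3 and set $U'=0$. By Hensel's lemma, $G(U,0)$ has a zero in $\wh K^\circ$ of norm at most $\varepsilon$. Thus $\psi$ extends to an integral algebra $S'$ that is \'etale over $S$, hence smooth of dimension at most $n$, in which $G(U,0)=0$. The image $a'$ of $X(U,0)$ satisfies $|a'-a|\le\varepsilon$. For small $\varepsilon$ we have $g(a')\ne0$, and as in Step~4 we get maps $R\to S'\to\wh K^\circ$ sending $a$ to $a'$.

The elements $a_{r+1},\dots,a_N$ form a $p$-basis of $\wh K$. By Lemma~\ref{lem:perturb}, for small $\varepsilon$ there is an isometric $k$-automorphism $\sigma$ of $\wh K$, as close to the identity as we wish, with $\sigma(a_j)=a'_j$ for $j>r$. Let $j\le r$, and let $Q_j$ be the separable minimal polynomial of $a_j$ over $k(a_{r+1},\dots,a_N)$. Both $\sigma(a_j)$ and $a'_j$ are roots of $\sigma(Q_j)$. The distances between the roots of $\sigma(Q_j)$ are the same as for $Q_j$. Hence $\sigma(a_j)=a'_j$ once $\varepsilon$ is small enough.

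All these conditions on $\varepsilon$ depend only on the presentation of $R$, so they can be imposed at the start of Step~3. Composing $S'\to\wh K^\circ$ with $\sigma^{-1}$, we factor the inclusion of $R$ through $S'$. Since $\dim S'\le n$, the image of $S'$ is algebraic over $K$. It is separable over $K$ because $\wh K$ is. It therefore lies in $V$, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\subsection{Very general valuations}

\begin{defn}
Let $F\subset K$ be a terminal extension of valued function fields with $\trdeg_FK=1$. We call it \emph{general} if every finite valued extension of $K$ is ordinary over $F$.
\end{defn}

\begin{theorem}\label{thm:general}
Let $K_0\subset K_1\subset\dots\subset K_d$ be valued function fields. Suppose that $K_0$ is Abhyankar and that each $K_i/K_{i-1}$ is a general terminal extension of transcendence degree one. Then every finite valued extension $K$ of $K_d$ satisfies (U) and (E). If $\wh K/K$ is separable, then $K$ also satisfies (U$^+$) and (E$^+$).
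\end{theorem}

\begin{proof}
We use induction on $d$. The case $d=0$ is Example~\ref{ex:known}. For $d>0$, the field $K$ is ordinary over $K_{d-1}$, and the induction hypothesis covers all finite valued extensions of $K_{d-1}$. Apply Proposition~\ref{prop:ascent} and Lemma~\ref{lem:E}.
\end{proof}

\begin{corollary}\label{cor:countable}
Suppose that $k$ is countable, and let $K_0\subset\dots\subset K_d$ be function fields over $k$ with $\trdeg_{K_{i-1}}K_i=1$. For each $i$ and each nontrivial absolute value $w$ of $K_{i-1}$ trivial on $k$, there is a countable set $\Sigma_i(w)$ of terminal extensions of $w$ to $K_i$ with the following property. If $v_0$ is Abhyankar on $K_0$, and each $v_i$ is a terminal extension of $v_{i-1}$ outside $\Sigma_i(v_{i-1})$, then the conclusions of Theorem~\ref{thm:general} hold.
\end{corollary}

\begin{proof}
Let $\Sigma_i(w)$ be the set of terminal extensions that are not general. The countable field $K_i$ has only countably many finite extensions. By Remark~\ref{rem:nonhenselian}, each of them carries finitely many exceptional extensions of $w$. Their restrictions to $K_i$ exhaust $\Sigma_i(w)$.
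\end{proof}

There are uncountably many choices at each step, already among points of type $4$. Indeed, the completed algebraic closure of $K_{i-1}$ has a countable dense subset, so a unit disc over it contains points of type $4$ of every radius in $(0,1)$.

\begin{corollary}\label{cor:index}
Let $k$ be any perfect field of characteristic $p$. Let $K_0\subset\dots\subset K_d$ be valued function fields, with $K_0$ Abhyankar and each step terminal of transcendence degree one. If $i(K_j/K_{j-1})=\infty$ for every $j$, then the conclusions of Theorem~\ref{thm:general} hold.
\end{corollary}

\begin{proof}
Every finite valued extension $K'$ of $K_j$ has $i(K'/K_{j-1})=\infty$. Each step is therefore general, by Remark~\ref{rem:nonhenselian}.
\end{proof}

\begin{example}
Let $k$ be algebraically closed, and let $\ell_1,\dots,\ell_d$ be distinct primes other than $p$. In the Hahn field $k((t^{\QQ}))$, set
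\[
y_j=\sum_{m\ge1}t^{1-\ell_j^{-m}},\qquad K_j=k(t,y_1,\dots,y_j).
\]
By Krasner's lemma, all truncations of $y_1,\dots,y_j$ lie in $K_j^h$. The value group of $K_j$ is therefore $\ZZ[1/(\ell_1\cdots\ell_j)]$. Each $K_j/K_{j-1}$ has infinite ramification index, and in particular is transcendental. The field $K_d$ has dimension $d+1$ and transcendence defect $d$, which is the largest possible. It does not lie in the completion of an Abhyankar function field, since its value group is not finitely generated.

Any function field $K$ of dimension $d+1$ over $k$ can be presented as a finite extension of $K_d$. Corollary~\ref{cor:index} applies to every extension of the valuation to $K$, whatever its wild ramification, inseparability, or defect over $K_d$.
\end{example}

\subsection{Fourfolds}
In dimension four, resolution of threefolds removes all conditions on the base of the fibration.

\begin{theorem}\label{thm:fourfolds}
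Let $F\subset K$ be function fields of transcendence degrees three and four over a perfect field $k$ of characteristic $p>0$. Fix any nontrivial absolute value on $F$ that is trivial on $k$. All but finitely many of its terminal extensions to $K$, including all those with $i(K/F)=\infty$, have the following property: $K$ satisfies (U), and it satisfies (U$^+$) if $\wh K/K$ is separable.
\end{theorem}

\begin{proof}
By Example~\ref{ex:known}, all finite valued extensions of $F$ satisfy (U$^+$). Apply Remark~\ref{rem:nonhenselian} and Proposition~\ref{prop:ascent}.
\end{proof}

The same argument constrains a possible counterexample in any dimension. Suppose that a valued function field $K$ fails (U), and that its transcendence degree is minimal among such fields. Then $K$ is exceptional over \emph{every} subfield $F\supset k$ for which $K/F$ is terminal of transcendence degree one. On each of the resulting curves, its valuation is one of at most $2\gamma$ exceptional points, and it is a limit of closed points of degree at most $2\gamma$. Our method gives no further information at such points.

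\begin{question}
Does Proposition~\ref{prop:ascent}(2) remain true at an exceptional terminal point?
\end{question}

By induction on the transcendence defect, a positive answer would give (U) for every rank one valuation of a function field over $k$.

\end{document}
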